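\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[headings]{fullpage}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\T{\mathbb{T}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cW{\mathcal{W}}
\def\cQ{\mathcal{Q}}
\def\sA{\mathsf{A}}
\def\sR{\mathsf{R}}
\def\sU{\mathsf{U}}
\def\sL{\mathsf{L}}
\def\eps{\varepsilon}
\def\seff{\sigma_{\mathrm{eff}}}
\def\dist{\operatorname{dist}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title[A mixing law for planar random mosaics]{A universal mixing law for the effective conductivity of planar random mosaics}
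\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the effective conductivity of a hexagonal mosaic whose cells have independent conductivities with an arbitrary common law. Up to a factor that is subpolynomial in the contrast, uniformly over all laws, it is the solution of McLachlan's general effective medium equation, an empirical formula from materials science. The exponent $t$ in this equation is a universal constant, and we prove that it is strictly larger than Bruggeman's value $1$. Insulating and perfectly conducting cells are allowed. As consequences, we obtain the scaling law of Efros, Shklovskii and Straley for two-phase composites, and Straley's formula for media with bottlenecks: if a neck of uniformly distributed width $V$ has conductance $V^a$, then the conductivity vanishes at the percolation threshold with exponent $\max\{t,a\}$.
\end{abstract}

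\maketitle

\section{Introduction}

A central aim of materials science is to predict how well a composite or porous medium conducts from a description of its microstructure. Neumann, Hirsch, Stan\v{e}k, Bene\v{s} and Schmidt \cite{NHSBS} gave a mathematical foundation to two descriptors used for this purpose: geodesic tortuosity, which accounts for the winding of paths, and constrictivity, which accounts for bottlenecks. The relationship between these descriptors and conductivity, however, was fitted to simulations \cite{Stenzel}. Two questions remain. Is there a formula for the effective conductivity that provably holds for a whole class of random media? And how do winding and bottlenecks combine?

The classical candidate for such a formula is Bruggeman's effective medium equation \cite{Bruggeman}. It is exact for certain hierarchical composites \cite{Milton}, but it disagrees with experiments at high contrast near a percolation threshold. McLachlan \cite{McLachlan,MBN} proposed to repair it by raising all conductivities to a power $1/t$. He wrote the resulting \emph{general effective medium equation} for two phases. For a medium with percolation threshold $1/2$ and an arbitrary distribution $\nu$ of local conductivities, it reads
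\begin{equation}\label{eq:gem}
\int\frac{g^{1/t}-\sigma^{1/t}}{g^{1/t}+\sigma^{1/t}}\,\nu(\mathrm dg)=0 .
\end{equation}
The equation is widely used to fit measurements. It was introduced as an interpolation formula, without a derivation.

Scaling arguments provide predictions for particular laws $\nu$. Efros and Shklovskii \cite{ES} and Straley \cite{Straley76} described mixtures of a good and a poor conductor. For media with necks of width $V$ and conductance $V^a$, $a>1$, Kogut and Straley \cite{KS} predicted that bottlenecks add $a-1$ to the conductivity exponent $t$. Straley \cite{Straley82} and Machta, Guyer and Moore \cite{MGM} later argued for a different answer, which in the plane is $\max\{t,a\}$. Halperin, Feng and Sen \cite{HFS} showed that such necks arise naturally in continuum media.

Rigorous results are much more limited. The duality of Keller and Dykhne \cite{Keller,Dykhne} gives the planar conductivity when $\log g$ has a symmetric law. For Bernoulli percolation there are exponent inequalities \cite{CC}, and Gu, Hutchcroft and Li \cite{GHL} recently found the order of the conductivity in high dimensions. High-contrast homogenization theory \cite{AK,AKL} bounds the length scale at which the effective conductivity emerges, but does not compute its value. For exactly critical percolation on the triangular lattice, \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} proved that resistances grow with an exponent $\zeta$, which lies in $[3/4,4/3]$ by \cite{MY}.

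In this paper we prove that \eqref{eq:gem}, with $t=4\zeta/3$, gives the effective conductivity of the independent hexagonal mosaic for \emph{every} law $\nu$, up to a subpolynomial factor that is uniform in $\nu$. We also prove that $t>1$. Together, these results confirm the two-phase scaling law and the formula $\max\{t,a\}$, and they refute the predictions of Bruggeman and of Kogut and Straley for this model.

The proof constructs a current as the average of a random path. The path is rerouted from large scales to small ones, so that cells of a given quality are used only about once per square of the corresponding correlation length. Where the path has to leave the good conductor, it does so along a random cutset that is well spread out on all scales at once. Besides classical planar percolation theory, the only input consists of two corollaries from the preprint \cite{DMMY}, restated as Theorem~A below. Our results are planar. We make no claim about dimension three, where the predictions of \cite{Straley82,HFS} take a different form.

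Section~\ref{sec:def} contains the definitions and main results. In Section~\ref{sec:proofs} the mixing law is reduced to the existence of crossings with small energy. Section~\ref{sec:paths} develops estimates for transport paths in near-critical percolation, and Section~\ref{sec:bottle} uses them to build the crossings. The inequality $t>1$ is shown in Section~\ref{sec:strict}. An arm estimate is verified in the appendix.

\section{Definitions and main results}\label{sec:def}

\subsection{Preliminaries}
Let $\T$ be the triangular lattice with unit mesh and origin $o$, and let $H_v$ be the closed hexagonal Voronoi cell of $v\in\T$. Let $(U_v)_{v\in\T}$ be independent and uniform on $(0,1)$, and put $\omega_p=\{v:U_v\le p\}$. Paths are self-avoiding lattice paths and are identified with their sets of sites. Loops created by concatenation are erased. An \emph{$\omega$-path} is a path contained in $\omega$. Distances and diameters are Euclidean.

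Give unit resistance to each edge between two sites of $\omega_{1/2}$. Let $\Lambda(z,k)$ be the lattice rhombus of side $2k$ centered at $z$, and let $\sR(z,k)$ be the effective resistance between $z$ and $\partial\Lambda(z,k)$. Let $\sR_k$ be the resistance between the left and right sides of a rhombus of $k\times k$ sites. Both are infinite if there is no connection. We write $\P_{\mathrm{IIC}}$ for the law of the incipient infinite cluster \cite{Kesten86}, the limit as $N\to\infty$ of the law of $\omega_{1/2}$ given $o\leftrightarrow\partial\Lambda(o,N)$.

\begin{thmA}[{\cite[Corollaries 1.2 and 1.3]{DMMY}}]
There are $\zeta\in[3/4,4/3]$ and numbers $\mathfrak q_k=k^{\zeta+o(1)}$ with the following properties.
\begin{enumerate}
\item For all $\eta,\alpha>0$ we have $\P_{\mathrm{IIC}}(\sR(o,k)\notin[k^{\zeta-\eta},k^{\zeta+\eta}])=O(k^{-\alpha})$.
\item Conditionally on $\sR_k<\infty$, the mean and each fixed quantile of $\sR_k$ are of order $\mathfrak q_k$.
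\end{enumerate}
\end{thmA}

Throughout the paper, $t=4\zeta/3$. Simulations give $t\approx1.31$ \cite{Grassberger}.

\subsection{Definitions}
Let $\nu$ be a law on $[0,\infty]$. We call it \emph{admissible} if $\nu(\{0\})<1/2$ and $\nu(\{\infty\})<1/2$, which means that insulating and perfectly conducting cells are both subcritical. Let $(g_v)_{v\in\T}$ be independent with law $\nu$, and put $g=g_v$ on $H_v$. We use the convention $0\cdot\infty=0$.

\begin{definition}
The conductance of the window $W_N=[0,N]^2$, $N\in\mathbb N$, is
\[
\widehat\sigma_N=\inf_u\int_{W_N}g\,|\nabla u|^2\,\mathrm dx,
\]
where $u$ ranges over Lipschitz functions equal to $0$ on the left side and to $1$ on the right side. The \emph{effective conductivity} $\seff$ denotes either of $\liminf_N\widehat\sigma_N$ and $\limsup_N\widehat\sigma_N$.
\end{definition}

All statements about $\seff$ hold almost surely for both choices. If $\nu$ has compact support in $(0,\infty)$, both equal the homogenized coefficient of $\nabla\cdot g\nabla$, see \cite{JKO}.

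The left-hand side of \eqref{eq:gem} is continuous in $\sigma\in(0,\infty)$ and decreases strictly from $1-2\nu(\{0\})>0$ to $2\nu(\{\infty\})-1<0$. Hence the following definition makes sense.

\begin{definition}
For an admissible law $\nu$, let $\sigma_*\in(0,\infty)$ be the solution of \eqref{eq:gem}, and let
\[
w=\int\min\{g/\sigma_*,\sigma_*/g\}^{1/t}\,\nu(\mathrm dg)\in(0,1].
\]
\end{definition}

\subsection{Main results}

\begin{theorem}\label{thm:main}
For every $\eta>0$ there is $C_\eta<\infty$ such that, for every admissible law $\nu$,
\[
C_\eta^{-1}\,w^{\eta}\,\sigma_*\le\seff\le C_\eta\,w^{-\eta}\,\sigma_* .
\]
\end{theorem}

No moment or regularity assumption is made. If $\nu$ is supported in $[g_0,\Pi g_0]$, then $\sigma_*$ lies in this interval and $w\ge\Pi^{-1/t}$. Thus $\seff=\Pi^{o(1)}\sigma_*$ as $\Pi\to\infty$, uniformly over all laws of contrast $\Pi$.

\begin{theorem}\label{thm:strict}
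We have $\zeta>3/4$. Hence $1<t\le16/9$.
\end{theorem}

The first application concerns two-phase composites.

\begin{corollary}\label{cor:two}
Let $g_v=1$ with probability $1/2+\eps$ and $g_v=h>0$ otherwise. As $(\eps,h)\to(0,0)$,
\[
\seff=\big(|\eps|+h^{1/(2t)}\big)^{o(1)}\times
\begin{cases}
\eps^{t}&\text{if }\eps\ge h^{1/(2t)},\\
h^{1/2}&\text{if }|\eps|\le h^{1/(2t)},\\
h|\eps|^{-t}&\text{if }\eps\le-h^{1/(2t)}.
\end{cases}
\]
\end{corollary}

The second application concerns bottlenecks.

\begin{corollary}\label{cor:necks}
Fix $a\ge0$. Let $g_v=0$ with probability $1/2-\eps$, and otherwise let $g_v=V_v^a$, where the neck width $V_v$ is uniform on $(0,1)$. As $\eps\downarrow0$,
\[
\seff=\eps^{\max\{t,a\}+o(1)} .
\]
\end{corollary}

The case $a=0$ shows that no other number can replace $t$ in Theorem~\ref{thm:main}. For $a\ge16/9$ the exponent is exactly $a$. This includes the value $a=5/2$ that models viscous flow between discs \cite{HFS}. For $1<a\le t$, a range that is nonempty by Theorem~\ref{thm:strict}, the necks have infinite mean resistance and still leave the exponent unchanged.

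Corollary~\ref{cor:necks} also answers, for this model, the second question of the introduction. The conducting phase, and hence its volume fraction and geodesic tortuosity, does not depend on $a$. Let $\sigma_0$ be its conductivity without bottlenecks, that is, for $a=0$. The counterpart of the critical radius of \cite{NHSBS} is the threshold $r_{\mathsf c}=2\eps/(1+2\eps)$ for the percolation of conducting cells of width at least $r$. Then
\[
\seff=\eps^{o(1)}\min\{\sigma_0,\,r_{\mathsf c}^{\,a}\}.
\]
So near the threshold the two effects combine through a minimum, and not through a product.

\section{Proofs}\label{sec:proofs}

A \emph{random path} or \emph{random set} $\gamma$ is sampled after the medium has been fixed, from a law $\bP$ that may depend on the medium. For $0<\eps<1/2$ and $\eps/16\le\delta\le1/2$, define the nondecreasing function
\begin{equation}\label{eq:f}
f(u)=f_{\eps,\delta}(u)=
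\begin{cases}
\big(\eps/(\frac12-u)\big)^t&\text{if }u\le\frac12-\eps,\\
(16\delta/\eps)^t&\text{if }\frac12-\eps<u\le\frac12+\delta,\\
\infty&\text{otherwise,}
\end{cases}
\end{equation}
and the weighted energy
\[
\cW(\gamma)=\sum_{v\in\T}f(U_v)\,\bP(v\in\gamma)^2 .
\]
A horizontal or vertical \emph{crossing} of a rectangle is a path within distance $1$ of the rectangle whose polygonal line joins the two corresponding sides inside it. The following result is proved in Section~\ref{sec:bottle}.

\begin{proposition}\label{prop:key}
For every $\eta>0$ there is $\eps_0\in(0,1/2)$ such that the following holds for $\eps\le\eps_0$ and $\eps/16\le\delta\le1/2$. Almost surely, for all large $N$, there are a random horizontal crossing of $[0,N]\times[1,N-1]$ and a random vertical crossing of $[1,N-1]\times[0,N]$, each with $\cW\le\eps^{-\eta}$.
\end{proposition}

We first explain why this two-parameter family controls all laws.

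\begin{proof}[Proof of Theorem~\ref{thm:main}]
By scaling, assume $\sigma_*=1$. Put $Y=g_o^{-1/t}$ and $G(y)=\P(Y\le y)$. Then $\E[1/(1+Y)]=1/2$ and $w=\E\min\{Y,1/Y\}$. For $0<y\le1$,
\begin{equation}\label{eq:G1}
\tfrac12\le G(y)+\P(y<Y\le1)+\E[1/Y;\,Y>1]\le G(y)+w/y .
\end{equation}
Moreover,
\[
\int_1^\infty\frac{G(y)-\frac12}{(1+y)^2}\,\mathrm dy
=\E\Big[\frac1{1+\max\{Y,1\}}-\frac1{2(1+Y)}\Big]
=\E\Big[\frac{\min\{Y,1\}}{2(1+Y)}\Big]\ge\frac w4 .
\]
Hence there is $y_0\in[1,4/w]$ such that
\begin{equation}\label{eq:G2}
\delta:=G(y_0)-\frac12\ge\frac w{16}+\frac{y_0w}{16\log(4/w)} .
\end{equation}
Indeed, otherwise the integral would be smaller than $w/16+w/16+w/8$.

Realize the medium so that $g_v^{-1/t}\le y$ if and only if $U_v\le G(y)$. If $w\le\eps_0$, then \eqref{eq:G1} and \eqref{eq:G2} give
\[
1/g_v\le(\log(4/w))^t\,f_{w,\delta}(U_v).
\]
If $w>\eps_0$, then $\delta\ge\eps_0/16$ and $y_0\le4/\eps_0$, so that $1/g_v\le(2/\eps_0^2)^tf_{\eps_0,\eps_0/16}(U_v)$. In both cases, Proposition~\ref{prop:key} yields for all large $N$ a random horizontal crossing $\gamma$ with
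\[
\sum_vg_v^{-1}\bP(v\in\gamma)^2\le\Gamma:=C_\eta w^{-2\eta}.
\]
The law of $1/g_v$ is admissible and has the same $\sigma_*$ and $w$. So there is also a random vertical crossing $\gamma'$ with $\sum_vg_v\bP(v\in\gamma')^2\le\Gamma$.

Give a curve in $W_N$ the cost $2$ per unit length inside $\bigcup_{v\in\gamma'}H_v$, and no cost elsewhere. Let $u_{\gamma'}(x)$ be the minimum of $1$ and the least cost of reaching $x$ from the left side. These hexagons cover the $1/4$-neighborhood of the polygonal line of $\gamma'$, so $u_{\gamma'}=1$ on the right side. The average $\bE u_{\gamma'}$ has gradient at most $2\bP(v\in\gamma')$ on $H_v$, and $H_v$ has area less than $1$. Therefore $\widehat\sigma_N\le4\Gamma$.

In the same way, $\gamma$ yields a Lipschitz function $\tilde u$ equal to $0$ on the bottom and to $1$ on the top, with $\int g^{-1}|\nabla\tilde u|^2\le4\Gamma$. Let $u$ be a competitor of finite energy in the definition of $\widehat\sigma_N$. Almost everywhere, $\nabla u=0$ on $\{g=\infty\}$ and $\nabla\tilde u=0$ on $\{g=0\}$. Hence
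\[
1=\oint_{\partial W_N}u\,\mathrm d\tilde u=\int_{W_N}\det(\nabla u,\nabla\tilde u)\le\Big(4\Gamma\int_{W_N}g|\nabla u|^2\Big)^{1/2}.
\]
This gives $\widehat\sigma_N\ge1/(4\Gamma)$. Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
With $y=\sigma_*^{1/t}$ and $b=h^{1/t}$, equation \eqref{eq:gem} becomes $y^2-2\eps(1-b)y-b=0$. In the three regimes, $y$ is of order $\eps$, $\sqrt b$ and $b/|\eps|$, respectively. Furthermore, $w\asymp y+b/y\asymp|\eps|+\sqrt b$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:necks}]
With $y=\sigma_*^{1/t}$, equation \eqref{eq:gem} becomes
\[
\int_0^1\frac{y}{x^{a/t}+y}\,\mathrm dx=\frac{2\eps}{1+2\eps}.
\]
As $y\to0$, the integral is of order $y$, $y\log(1/y)$ or $y^{t/a}$, according as $a<t$, $a=t$ or $a>t$. Hence $\sigma_*=\eps^{\max\{t,a\}+o(1)}$. The cells with $V_v>1/2$ give $w\ge y/4$ for small $\eps$, so the error factor in Theorem~\ref{thm:main} is $\eps^{o(1)}$.
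\end{proof}

\section{Analysis of transport paths}\label{sec:paths}

\subsection{Conventions and tools}
Let $\sA(z;r,r')=\{v\in\T:r\le|v-z|<r'\}$. A crossing of this annulus is a path in it from a neighbor of $\{|v-z|<r\}$ to a neighbor of $\{|v-z|\ge r'\}$. A set $\omega$ has \emph{four arms} in an annulus $\sA$ if at least two components of $\omega\cap\sA$ contain a crossing. Let $a_4(r,r')$ be the probability of this event for $\omega_{1/2}$ and $z=o$, and let $L(p)$ be the correlation length. We use the FKG and BK inequalities \cite{Grimmett} and the following facts \cite{Kesten87,SW,Nolin}.
\begin{itemize}
\item[(P1)] $a_4(r,r')=(r/r')^{5/4+o(1)}$ as $r'/r\to\infty$, and $L(p)=|p-1/2|^{-4/3+o(1)}$ as $p\to1/2$.
\item[(P2)] The Russo--Seymour--Welsh (RSW) bounds hold for $\omega_p$ and its complement, uniformly on scales up to $L(p)$.
\item[(P3)] For $p>1/2$, a given site lies on a path of diameter at least $\ell$ in $\T\setminus\omega_p$ with probability at most $Ce^{-c\ell/L(p)}$.
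\end{itemize}

Fix an integer $K\ge8$ and put $\kappa=1/K$. Let $n$ be a large real parameter. Constants $c,C$ may depend on $K$, but not on $n$. As in \cite{EKY}, we write $X\prec Y$ if, for all $\eta,\alpha>0$,
\[
\P(X>n^\eta Y)\le n^{-\alpha}\qquad\text{for all large }n,
\]
uniformly in positions, scales and percolation parameters. An event holds \emph{with overwhelming probability} if it fails with probability $O(n^{-\alpha})$ for every $\alpha$. These notions are stable under a fixed number of products and under union bounds over polynomially many cases. All scales are at most polynomial in $n$. A statement about ``every path'' or ``every random path'' is meant simultaneously for all those in a given ball of polynomial radius.

Let $\cQ_m$ be the grid partition of the plane into squares of side $m\ge1$, and let $CQ$ be the square concentric with $Q$ and $C$ times as large. For a random set $\gamma$, put
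\[
\cE(\gamma)=\sum_{v\in\T}\bP(v\in\gamma)^2,\qquad
\cE_m(\gamma)=\sum_{Q\in\cQ_m}\bP(\gamma\cap Q\neq\emptyset)^2,
\]
so that $\cE_1\asymp\cE$. If $\sR$ is the effective resistance between two disjoint sets in a finite subgraph of $\T$, then
\begin{equation}\label{eq:thomson}
\tfrac13\sR\le\min_\gamma\cE(\gamma)\le12\,\sR,
\end{equation}
where $\gamma$ ranges over random paths joining them. This follows from Thomson's principle and the decomposition of the unit current into paths \cite[Chapters 2 and 3]{LP}, since degrees are at most $6$. The following properties are elementary.
\begin{itemize}
\item[(E1)] The square roots of $\cE$, $\cE_m$ and $\cW$ are monotone, and subadditive under unions.
\item[(E2)] If $\gamma'$ lies within distance $Cm$ of $\gamma$, then $\cE_m(\gamma')\le C'\cE_m(\gamma)$.
\item[(E3)] A nonempty random set in a fixed ball of radius $\ell\ge m$ has $\cE_m\ge c(m/\ell)^2$.
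\item[(E4)] Let $\cF\in\{\cE,\cW\}$. Sample a finite list of items, of which $N_Q$ are assigned to $Q\in\cQ_m$. For each item assigned to $Q$, sample a subset of $CQ$ whose conditional law has $\cF\le D$. Then the union of all these subsets has $\cF\le C'D\sum_Q(\bE N_Q)^2$.
\end{itemize}
For (E4), let $\phi_Q(v)$ be the expected number of subsets assigned to $Q$ that contain $v$. By Minkowski's inequality, $\phi_Q$ has norm at most $\sqrt D\,\bE N_Q$ in the weighted $\ell^2$-space defining $\cF$. The supports of the $\phi_Q$ have bounded overlap, which gives the claim.

\begin{lemma}\label{lem:block}
Let $1\le m\le\ell$, and assume $p\le1/2$ or $m\le L(p)$. For a given ball of radius $\ell$, there is a set of $\prec(\ell/m)^2$ sites that hits every $\omega_p$-path of diameter at least $m$ meeting the ball.
\end{lemma}
\begin{proof}
For $m\le100$, take all sites in the ball. Otherwise each such path crosses one of $O((\ell/m)^2)$ annuli $\sA(z;m/10,m/5)$. By (P2) and the BK inequality, the maximal number of disjoint crossings of such an annulus has a uniform exponential tail. Now apply Menger's theorem.
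\end{proof}

To \emph{cut a path at scale $m$} means to split it into consecutive pieces that share their ends, stopping each piece as soon as its diameter reaches $m$. The pieces have diameter at most $2m$, and all but the last have diameter at least $m$. In the setting of Lemma~\ref{lem:block}, only $\prec(\ell/m)^2$ of them meet a ball of radius $\ell$. Assigning each piece to the square containing its first site, we obtain the following from (E4).

\begin{lemma}\label{lem:reroute}
Let $p\le1/2$ and $\cF\in\{\cE,\cW\}$. Suppose that the ends of every $\omega_p$-path of diameter at most $2m$ are joined by a random path of diameter at most $Cm$ with $\cF\prec D$. Then every random $\omega_p$-path $\gamma$ can be rerouted along these paths, keeping its ends and staying within distance $Cm$ of $\gamma$, so that the result has $\cF\prec D\,\cE_m(\gamma)$.
\end{lemma}

For $1\le m\le s\le n$ we consider an upper and a lower estimate.
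\begin{itemize}
\item $\sU_p(m,s)$: the ends of every $\omega_p$-path of diameter at most $2s$ are joined by a random $\omega_p$-path of diameter at most $Cs$ with $\cE_m\prec(s/m)^\zeta$.
\item $\sL_p(m,s)$: every random $\omega_p$-path $\gamma$ of diameter at least $s$ has $\cE_m(\gamma)\succ(s/m)^\zeta\cE_s(\gamma)$.
\end{itemize}

The lower estimate can be checked locally. An \emph{$s$-passage} is a random path whose ends are at distance at least $s/2$ and which lies in $CQ$ for a fixed $Q\in\cQ_s$. For $\sL_p(m,s)$ it suffices that
\begin{equation}\label{eq:local}
\cE_m(\gamma)\succ(s/m)^\zeta\qquad\text{for every $s$-passage $\gamma$ in $\omega_p$.}
\end{equation}
Indeed, let $\gamma$ have diameter at least $s$. Conditioned on meeting $Q\in\cQ_s$, it contains an $s$-passage in $5Q$. So the squares of $\cQ_m$ meeting $5Q$ contribute $\succ(s/m)^\zeta\bP(\gamma\cap Q\ne\emptyset)^2$ to $\cE_m(\gamma)$, and we sum over $Q$.

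\subsection{Critical regime}
Theorem~A controls the resistance from a point to a distant boundary. To join two prescribed points, we close a bounded number of sites and thereby force two currents through a common site.

\begin{proposition}\label{prop:crit}
For $1\le m\le s\le n$, both $\sL_{1/2}(m,s)$ and $\sU_{1/2}(m,s)$ hold, the latter with $C=4$.
\end{proposition}
\begin{proof}
Sites of $\omega_{1/2}$ are called open.

\emph{Step 1: removing the conditioning.} By the RSW and FKG inequalities, a given site of $\partial\Lambda(o,k)$ has a neighbor joined to $\partial\Lambda(o,N)$ outside $\Lambda(o,k)$ with probability at least $ck^{-C}\P(o\leftrightarrow\partial\Lambda(o,N))$. So every event $B\subset\{o\leftrightarrow\partial\Lambda(o,k)\}$ depending only on $\Lambda(o,k)$ satisfies $\P(B)\le Ck^C\P_{\mathrm{IIC}}(B)$. We use Theorem~A(i) for $k\ge n^\eta$, and the bounds $1/6\le\sR(z,k)\le Ck^2$ for smaller $k$. This gives
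\begin{equation}\label{eq:arm}
k^\zeta\prec\sR(z,k)\prec k^\zeta\qquad\text{whenever }\sR(z,k)<\infty .
\end{equation}
For every event $B$ and finite set $Z$ we have $\P(\omega_{1/2}\setminus Z\in B)\le2^{\#Z}\P(\omega_{1/2}\in B)$. Hence, for each fixed $k_0$, \eqref{eq:arm} holds simultaneously in all configurations $\omega_{1/2}\setminus Z$ with $\#Z\le k_0$.

\emph{Step 2: $\sL_{1/2}(1,s)$.} Let $\gamma$ be an open $s$-passage. By (E3) we may assume $s\ge100$. By Lemma~\ref{lem:block}, some site $z$ has $\bP(z\in\gamma)\succ1$. If $z\in\gamma$, then $\gamma$ joins $z$ to $\partial\Lambda(z,\lfloor s/10\rfloor)$. Thus \eqref{eq:thomson} and \eqref{eq:arm} give $\cE(\gamma)\succ s^\zeta$, which is \eqref{eq:local}.

\emph{Step 3: $\sU_{1/2}(1,s)$.} Fix $\eta,\alpha>0$, and let $\pi$ be an open path of diameter $D\le2s$. If $D\le n^\eta$, then $\pi$ itself has energy $O(n^{2\eta})$. Otherwise, cut $\pi$ at scale $\ell=Dn^{-\eta}$ into $\prec n^{2\eta}$ pieces. Let $\pi'$ be a piece, with ends $x$ and $y$.

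The annulus $\sA(x;3\ell,D/100)$ has an open crossing with probability at most $Cn^{-c\eta}$. Apply the BK inequality, Menger's theorem and a union bound over $x$ and $D$. We obtain $k_0=k_0(\eta,\alpha)$ such that, except with probability $n^{-\alpha}$, the open crossings of each such annulus are blocked by $k_0$ of its sites. So there is a set $Z$, disjoint from $\pi'$ and with $\#Z\le k_0$, that hits every open path from $\pi'$ to $T=\{v:|v-x|\ge D/100\}$. Take $Z$ minimal under inclusion. Then each $z\in Z$ is joined to $\pi'$ by an open path avoiding $Z\setminus\{z\}$.

A subpath of $\pi$ leads from $x$ to distance at least $D/2$. Let $z$ be its last site in $Z$, and close all other sites of $Z$. Put $k=\lfloor D/10\rfloor$. In the new configuration, $x$ is still joined to $\partial\Lambda(x,k)$, and $y$ to $\partial\Lambda(y,k)$. By Step~1 and \eqref{eq:thomson}, both connections can be made inside the respective rhombi by random paths with $\cE\prec D^\zeta$. Both boundaries lie in $T$, so both paths contain $z$. Their union therefore joins $x$ to $y$.

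Concatenating over the pieces gives a random open path of diameter at most $2D$ with $\cE\prec n^{4\eta}D^\zeta$. Since $\eta$ and $\alpha$ are arbitrary, the claim follows.

\emph{Step 4: general $m$.} Reroute an open $s$-passage $\gamma$ by Lemma~\ref{lem:reroute} and $\sU_{1/2}(1,m)$. The result $\gamma'$ is again an open $s$-passage, with a larger constant. By Step~2,
\[
s^\zeta\prec\cE(\gamma')\prec m^\zeta\cE_m(\gamma),
\]
which proves $\sL_{1/2}(m,s)$. Next, let $\gamma$ be a random path given by $\sU_{1/2}(1,s)$. Its realizations of diameter less than $m$ meet only $O(1)$ fixed squares of $\cQ_m$. Applying $\sL_{1/2}(1,m)$ to the other realizations gives $\cE_m(\gamma)\prec1+m^{-\zeta}\cE(\gamma)\prec(s/m)^\zeta$.
\end{proof}

\subsection{Near-critical regime}
For $1\le s\le n$ put
\[
\Delta_s=s^{-3/4}n^{-4\kappa},
\]
and call $p$ \emph{$s$-near-critical} if $|p-1/2|\le\Delta_s$. Then $p$ is also $s'$-near-critical for $s'\le s$, and $L(p)\ge sn^\kappa$ for large $n$ by (P1).

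\begin{proposition}\label{prop:near}
Let $p$ be $s$-near-critical.
\begin{enumerate}
\item If $p\le1/2$ and $m\le s\le mn^\kappa$, then $\sU_p(m,s)$ holds.
\item If $p\ge1/2$, then $\sU_p(1,s)$ and $\sL_p(1,s)$ hold.
\end{enumerate}
\end{proposition}

The configurations $\omega_p$ and $\omega_{1/2}$ may differ at many sites, but few of these sites matter for connections. Fix $s$ and let $X=\{v:|U_v-1/2|\le\Delta_s\}$. A \emph{modification} is a set of sites that agrees with $\omega_{1/2}$ outside $X$. A site $v$ is \emph{$\ell$-important} if $v\in X$ and either $\ell<10$ or some modification has four arms in $\sA(v;1,\ell)$. It is then $\ell'$-important for all $\ell'\le\ell$. For large $n$,
\begin{equation}\label{eq:stab}
\P(v\text{ is $\ell$-important})\le C\Delta_s\,\ell^{-5/4+\kappa},\qquad1\le\ell\le s .
\end{equation}
This is a form of the stability estimate of Garban, Pete and Schramm \cite{GPS}. A short proof is given in Appendix~\ref{app}.

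\begin{lemma}\label{lem:count}
For $1\le\ell\le s$, a ball of radius $C\ell n^\kappa$ contains $\prec1$ sites that are $\ell$-important.
\end{lemma}
\begin{proof}
By \eqref{eq:stab}, a square $Q\in\cQ_\ell$ contains such a site with probability at most $Cn^{-3\kappa}$. This event depends only on the labels in $3Q$. The ball meets $O(n^{2\kappa})$ squares, so the probability that $9k$ of them contain such a site is at most $(Cn^{-\kappa})^k$. Thus $\prec1$ squares do, which finishes the proof if $\ell=1$. Otherwise, apply the assertion for $\ell'=\max\{1,\ell n^{-\kappa}\}$ inside each of these squares. The recursion ends after at most $K$ steps.
\end{proof}

\begin{lemma}\label{lem:shadow}
Let $p$ and $q$ be $s$-near-critical, let $1\le m\le s$, and let $\gamma$ be an $\omega_q$-path from $x$ to $y$.
\begin{enumerate}
\item There is a path $\gamma'$ from $x$ to $y$, within distance $m$ of $\gamma$, such that every $v\in\gamma'\setminus\omega_p$ lies on $\gamma$ and is $\min\{m,|v-x|,|v-y|\}$-important.
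\item If $\gamma$ has diameter at most $2s$, then $x$ and $y$ are joined by a path of diameter at most $4s$ made of $\prec1$ sites of $\gamma$ and $\prec1$ $\omega_p$-paths of diameter at most $2s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V$ be the set of sites within distance $m$ of $\gamma$. Choose a minimal set $J\subset\gamma\setminus\omega_p$ such that $(\omega_p\cap V)\cup J$ contains a path $\gamma'$ from $x$ to $y$. Then $J\subset X$, and $\omega_p\cup J$ is a modification. Let $v\in J$ with $\ell=\min\{m,|v-x|,|v-y|\}\ge10$. Deleting $v$ separates $x$ from $y$. So the two halves of $\gamma'$ cross $\sA(v;1,\ell)\subset V$ in different components. This proves (i).

For (ii), take $m=s$. The sites of $J$ whose distance from $\{x,y\}$ lies in $[\ell,2\ell)$ are $\min\{\ell,s\}$-important. Summing the bound of Lemma~\ref{lem:count} over dyadic $\ell\le2s$ gives $\#J\prec1$. Finally, cut the subpaths between the sites of $J$ at scale $s$.
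\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:near}]
(i) Let $\pi$ be an $\omega_p$-path from $x$ to $y$ of diameter at most $2s$. Let $F$ consist of $x$, $y$ and all $m$-important sites within distance $3s$ of $x$. By Lemma~\ref{lem:count}, $\#F\prec1$. Split $\pi$ into consecutive pieces, stopping a piece that starts at $u$ as soon as its diameter reaches
\[
d(u)=\max\{m,\dist(u,F)/8\}\le s .
\]
The pieces with $d(u)\in[\ell,2\ell)$ start within distance $16\ell$ of $F$. By Lemma~\ref{lem:block} and summation over dyadic $\ell$, there are $\prec1$ pieces in total.

Keep the pieces with $d(u)=m$, each of which has $\cE_m=O(1)$. Replace every other piece by the random $\omega_{1/2}$-path given by $\sU_{1/2}(m,d(u))$. Its diameter is at most $4d(u)=\dist(u,F)/2$. So it stays at distance more than $m$ from $F$, and within distance $3s$ of $x$. We obtain a random $\omega_{1/2}$-path $\gamma$ from $x$ to $y$ with $\cE_m(\gamma)\prec(s/m)^\zeta$.

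Now apply Lemma~\ref{lem:shadow}(i) to each realization of $\gamma$. A site of $\gamma'\setminus\omega_p$ would lie on a replaced piece. It would then be $m$-important and belong to $F$, which is impossible. Hence $\gamma'$ is an $\omega_p$-path, and (E2) finishes the proof.

(ii) The upper estimate follows from Lemma~\ref{lem:shadow}(ii), applied with $(1/2,p)$ in place of $(p,q)$, together with $\sU_{1/2}(1,s)$ and (E1).

The lower estimates multiply along a chain of at most $K$ scales. So it suffices to prove \eqref{eq:local} when $s\le mn^\kappa$. Fix $\eta>0$, and let $\gamma$ be an $s$-passage in $\omega_p\cap CQ$. If $s\le mn^{2\eta}$, then (E3) gives \eqref{eq:local} up to a factor $n^{O(\eta)}$. Assume therefore that $s>mn^{2\eta}$.

With overwhelming probability, $CQ$ contains at most $n^{\eta/2}$ sites that are $m$-important. Their distances from the first site of $\gamma$ leave a gap of length at least $sn^{-\eta/2}/4$ in $[0,s/2]$. Hence $\gamma$ has a subpath without $m$-important sites whose ends are at distance at least $sn^{-\eta/2}/5$. Lemma~\ref{lem:shadow}(i) turns this subpath into a path that lies in $\omega_{1/2}$, except within distance $m$ of its ends. So there is an $\omega_{1/2}$-path $\gamma''$ of diameter at least $s'=sn^{-\eta}$ within distance $m$ of $\gamma$. By (E2), Proposition~\ref{prop:crit} and (E3),
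\[
\cE_m(\gamma)\ge c\,\cE_m(\gamma'')\succ(s'/m)^\zeta\,\cE_{s'}(\gamma'')\ge c\,n^{-4\eta}(s/m)^\zeta .
\]
Since $\eta$ is arbitrary, \eqref{eq:local} follows.
\end{proof}

\section{Analysis of bottleneck effects}\label{sec:bottle}

In this section we prove Proposition~\ref{prop:key}. Given $K$ and a small $\eps$, define $n$ by $\eps=\Delta_n$. For $0\le j\le K$ put
\[
s_j=n^{j\kappa},\qquad p_j=\tfrac12-\Delta_{s_j}.
\]
Then $p_K=1/2-\eps$. The choice $t=4\zeta/3$ enters through the identity
\begin{equation}\label{eq:fp}
f(p_j)=(s_j/n)^\zeta .
\end{equation}
We write $X\lessapprox Y$ if $X\prec n^{C_*\kappa}Y$ for a constant $C_*$ that does not depend on $K$. Sites of $\omega_{1/2-\eps}$ are called \emph{black}, and all other sites \emph{white}. Finally, let
\[
M=n^{1+8\kappa},\qquad R=[0,3M]\times[0,M],\qquad R'=[-M,4M]\times[M/3,2M/3].
\]

The first lemma shows that a connection can be made at a cost not much larger than that of a single worst site.

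\begin{lemma}\label{lem:weighted}
Let $0\le j\le K$, and let $q$ be $s_j$-near-critical. The ends of every $\omega_q$-path of diameter at most $2s_j$ are joined by a random path of diameter at most $Cs_j$ with
\[
\cW\prec n^{\kappa\zeta}f(p_j)+f(q)\lessapprox f(q).
\]
\end{lemma}

The second lemma spreads out the places where a crossing leaves the black phase.

\begin{lemma}\label{lem:cut}
There is a random set $S$ of white sites with the following properties.
\begin{enumerate}
\item $\cE_s(S)\lessapprox(s/n)^\zeta$ for $1\le s\le M$.
\item There is a path of black sites and sites of $S$ that lies within distance $1$ of $R'$ and whose ends are within distance $1$ of the left and right sides of $R'$, respectively.
\end{enumerate}
\end{lemma}

We deduce Proposition~\ref{prop:key} first and prove the two lemmas afterwards.

\subsection{Construction of crossings}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
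Put $q=1/2+\delta$ and $m=\delta^{-4/3}n^\kappa$. Since $\delta\ge\eps/16$, we have $m=O(n^{1+7\kappa})=o(M)$. Also, \eqref{eq:f} gives $f(q)\lessapprox(n/m)^\zeta$.

\emph{Step 1: bridges.} Call a site \emph{anchored} if it lies on an $\omega_q$-path of diameter at least $m$. By (P1), $m\ge n^{\kappa/2}L(q)$ for large $n$. By (P3), with overwhelming probability no path in $\T\setminus\omega_q$ near $R'$ has diameter $m/100$ or more. By duality, all rectangles of width $m/20$ near $R'$ are then crossed lengthwise in $\omega_q$. Such crossings form a grid that meets every path of diameter $m/2$. Consequently, every point near $R'$ is within distance $m$ of an anchored site, and any two anchored sites at distance at most $10m$ are joined by an $\omega_q$-path of diameter at most $Cm$.

We claim that two such sites are also joined by a random path of diameter at most $Cm$ with
\begin{equation}\label{eq:bridge}
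\cW\lessapprox f(q)\lessapprox(n/m)^\zeta .
\end{equation}
We call it a \emph{bridge}. If $\delta>\Delta_1$, then $m\le n^{7\kappa}$, and the $\omega_q$-path itself will do. Otherwise, let $j\le K$ be maximal with $\delta\le\Delta_{s_j}$. Then $s_j\le m\le s_jn^{8\kappa}$. Cut the $\omega_q$-path at scale $s_j$ into $\lessapprox1$ pieces, and apply Lemma~\ref{lem:weighted} to each of them. This proves \eqref{eq:bridge}.

\emph{Step 2: crossing $R$.} Sample $S$, and let $\pi$ be a path as in Lemma~\ref{lem:cut}(ii). A \emph{stretch} is a maximal black subpath of $\pi$ that has diameter at least $m$. Its sites are anchored, and each of its ends is adjacent to $S$ or is an end of $\pi$. Every site of $\pi$ outside the stretches lies within distance $2m$ of $S$.

Call $Q\in\cQ_m$ \emph{active} if it contains a site of $\pi$ within distance $2m$ of $S$. For each active square, choose an anchored site $z_Q$ within distance $m$ of its center. Join $z_Q$ by bridges to $z_{Q'}$ for all active squares $Q'$ touching $Q$, and to all ends of stretches in $Q$. By Lemma~\ref{lem:block}, each active square needs $\prec1$ bridges. By (E4), (E2), \eqref{eq:bridge} and Lemma~\ref{lem:cut}(i), the union of all bridges has
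\[
\cW\lessapprox(n/m)^\zeta\,\cE_m(S)\lessapprox1 .
\]

Next we replace the stretches. Consider those with diameter in $(s_{j-1},s_j]$, where $1\le j\le K$. None of them is all of $\pi$, so each can be assigned to a square of $\cQ_{s_j}$ containing an adjacent site of $S$. By Lemma~\ref{lem:block}, a square receives $\prec n^{2\kappa}$ of them. Lemma~\ref{lem:weighted}, applied with $p_K$ in place of $q$, joins the ends of each by a random path of diameter at most $Cs_j$ with $\cW\lessapprox f(p_K)=1$. By (E4), the union of these paths has
\[
\cW\lessapprox\cE_{s_j}(S)\lessapprox1 .
\]
The stretches of diameter larger than $n$ are cut at scale $n$. This gives $\prec(M/n)^2\lessapprox1$ pieces in total, and Lemma~\ref{lem:weighted} replaces each at cost $\lessapprox1$.

The bridges and the replaced stretches form a connected set within distance $o(M)$ of $R'$. It comes within distance $o(M)$ of both ends of $\pi$, so it contains a horizontal crossing of $R$. By (E1), there is a constant $C_*$, independent of $K$, such that with overwhelming probability $R$ has a random horizontal crossing with $\cW\le n^{C_*\kappa}$. This holds uniformly in $\delta$. The same argument applies to every translate of $R$ and to vertical rectangles.

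\emph{Step 3: large windows.} For $z\in\mathbb Z^2$, consider the four $3M\times M$ rectangles that have the square $2Mz+[0,M]^2$ at one end. Call $z$ \emph{good} if each has a random lengthwise crossing with $\cW\le n^{C_*\kappa}$. The union of the four crossings is connected, and the unions belonging to neighboring good sites intersect.

The good sites form a process with bounded range of dependence, and their probability tends to $1$ as $\eps\to0$. We apply Menger's theorem, the Peierls bound for paths with few good sites, and the Borel--Cantelli lemma. For small $\eps$, almost surely for all large $N$, there are at least $cN/M$ disjoint paths of good sites whose squares traverse $[-10M,N+10M]\times[N/4,3N/4]$ horizontally.

Choose one of these paths uniformly, and sample the crossings along it. By (E4), their union contains a random horizontal crossing of $[0,N]\times[1,N-1]$ with
\[
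\cW\le C\,(N/M)^2\,(M/N)^2\,n^{C_*\kappa}\le C\eps^{-4C_*\kappa/3}.
\]
Vertical crossings are obtained in the same way. Choose first $K$ with $4C_*\kappa/3<\eta$, and then $\eps_0$ small enough.
\end{proof}

\subsection{Avoidance of weak cells}

\begin{proof}[Proof of Lemma~\ref{lem:weighted}]
The second bound holds because $q\ge p_j$. We prove the first by induction on $j$. For $j=0$, the given path has boundedly many sites, each of weight at most $f(q)$.

Let $j\ge1$, and suppose first that $q=p_j$. By Proposition~\ref{prop:near}(i), the two ends are joined by a random $\omega_{p_j}$-path $\gamma$ of diameter at most $Cs_j$ with $\cE_{s_{j-1}}(\gamma)\prec n^{\kappa\zeta}$. The parameter $p_j$ is $s_{j-1}$-near-critical. So, by the induction hypothesis and \eqref{eq:fp}, the ends of every $\omega_{p_j}$-path of diameter at most $2s_{j-1}$ can be joined with
\[
\cW\prec n^{\kappa\zeta}f(p_{j-1})+f(p_j)=2f(p_j).
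\]
Lemma~\ref{lem:reroute} turns $\gamma$ into a random path with $\cW\prec n^{\kappa\zeta}f(p_j)$, as required. Note that the factor $n^{\kappa\zeta}$ does not accumulate.

For general $q$, apply Lemma~\ref{lem:shadow}(ii) with $p=p_j$ and $s=s_j$. It yields $\prec1$ sites of weight at most $f(q)$, and $\prec1$ paths covered by the previous case. We conclude by (E1).
\end{proof}

\subsection{Random cutsets}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
The white sites have the law of $\omega_{1/2+\eps}$. So Proposition~\ref{prop:near}(ii) and Lemma~\ref{lem:block} apply to them at every scale $s\le n$.

Let $\mathcal P$ be the set of white paths of diameter at least $n$ in $V=[-2M,5M]\times[M/2,M]$. If $\mathcal P$ is empty, then no white path traverses $R'$ vertically, and $S=\emptyset$ works by duality. Otherwise, let $\gamma_*$ minimize $\cE$ among random elements of $\mathcal P$, and put
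\[
\rho(v)=\bP(v\in\gamma_*)/\cE(\gamma_*).
\]
This is the extremal metric of $\mathcal P$, cf.\ \cite{Duffin}. Perturbing the law of $\gamma_*$ towards a fixed $\pi\in\mathcal P$ shows that $\sum_{v\in\pi}\rho(v)\ge1$. By the lower estimate and (E3),
\begin{equation}\label{eq:rho}
\sum_v\rho(v)^2=\frac1{\cE(\gamma_*)}\prec\frac{n^{-\zeta}}{\cE_n(\gamma_*)}\lessapprox n^{-\zeta}.
\end{equation}

For a white site $v$, let $h(v)\in[0,\infty]$ be the least value of $\sum_{u\in\pi}\rho(u)$ over white paths $\pi$ from the half-plane $\{x_2\le M/3+1\}$ to $v$. With $\lambda$ uniform on $(0,1)$, define
\[
S=\{v\text{ white}:h(v)-\rho(v)<\lambda\le h(v)\}\subset V .
\]
Let $v_0,\dots,v_k$ be a white path traversing $R'$ from bottom to top, up to distance $1$. Then $h(v_0)=0$. Also $h(v_k)\ge1$, because every white path from the half-plane to $v_k$ ends with an element of $\mathcal P$. The first $v_i$ with $h(v_i)\ge\lambda$ belongs to $S$. So $S$ blocks all such paths, and planar duality gives (ii).

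For $s>n$, assertion (i) follows from $\cE_s(S)\le C(M/s)^2$. Let $s\le n$ and $Q\in\cQ_s$. By Lemma~\ref{lem:block}, a set $Z$ with $\#Z\prec1$ hits all white paths of diameter at least $s$ meeting $Q$. A site $x\in Q$ can belong to $S$ only if $x\in V$ and $h(x)<\infty$. It is then the start of a white path of diameter at least $s$. So it is joined to some $z\in Z$ by a white path of diameter at most $2s$.

By the upper estimate, $x$ and $z$ are joined by a random white path in $CQ$ with $\cE\prec s^\zeta$. By the Cauchy--Schwarz inequality, its expected $\rho$-length is at most a number $b_Q$, independent of $x$ and $z$, with
\[
b_Q^2\prec s^\zeta\sum_{v\in CQ}\rho(v)^2 .
\]
Therefore $h(x)\le h(z)+b_Q$ and $h(z)\le h(x)-\rho(x)+b_Q$. So $x\in S$ forces $|\lambda-h(z)|\le b_Q$, and $\bP(S\cap Q\ne\emptyset)\le2b_Q\,\#Z$. Squaring, summing over $Q$ and using \eqref{eq:rho} proves (i).
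\end{proof}

\section{Strict inequality for the exponent}\label{sec:strict}

The bound $\zeta\ge3/4$ reflects the fact that pivotal sites are in series, as in \cite{Coniglio}. We add the contributions of doubly connected pieces of all sizes. In this section $p=1/2$, and we use lattice coordinates, in which rhombi are squares.

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
Put $k_i=1000^i$, and let $\Lambda$ be a rhombus of $N\times N$ sites with $N=k_j$. A \emph{block} is a member of the regular partition of $\Lambda$ into rhombi of side $k_i$, for some $i<j$. Let $\sR(B)$ be the left-right resistance of a block $B$.

Call $B$ a \emph{gate} if $\Lambda$ has an open left-right crossing and, for every such crossing $\gamma$, the set $\gamma\cap B$ contains a left-right crossing of $B$. A gate is \emph{minimal} if it contains no smaller gate. Minimal gates are disjoint, so \eqref{eq:thomson} gives
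\begin{equation}\label{eq:series}
36\,\sR_N\,\mathbf 1\{\sR_N<\infty\}\ge\sum_{B\text{ minimal gate}}\sR(B).
\end{equation}

Let $B$ be a block of large side $k$ in the central third of $\Lambda$, and rescale so that $B=[-1,1]^2$. Consider the event that both of the following hold.
\begin{enumerate}
\item $B$ has a closed left-right crossing joined to the top of $\Lambda$ by a closed path, and another one joined to the bottom.
\item $\Lambda$ has two open left-right crossings that meet $B$ only within $[-1,1]\times[0.2,0.4]$ and $[-1,1]\times[-0.4,-0.2]$, respectively.
\end{enumerate}

This event has probability at least $c\,a_4(k,N)$, by the following gluing construction. Take closed horizontal crossings of $[-2,2]\times\pm[0.6,0.8]$, open horizontal crossings of $[-5,5]\times\pm[0.2,0.4]$, and open vertical crossings of $\pm[4,5]\times[-0.5,0.5]$. By arm separation \cite{Kesten87,Nolin}, with probability at least $c\,a_4(k,N)$ there are four well-separated alternating arms from prescribed intervals on the sides of $20B$ to the corresponding sides of $\Lambda$. Attach the closed arms to the closed crossings through vertical corridors, and the open arms to the open vertical crossings through horizontal corridors. The regions used by the two colors are disjoint. So RSW and the generalized FKG inequality \cite{Nolin} show that all of this costs only a constant factor.

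On this event, $B$ is a gate. Indeed, suppose that $\gamma$ is an open left-right crossing of $\Lambda$ and that $\gamma\cap B$ contains no left-right crossing of $B$. Then $B\setminus\gamma$ contains a top-bottom crossing of $B$. Together with the closed paths in (i), it yields a top-bottom crossing of $\Lambda$ disjoint from $\gamma$, which is impossible. The gate is minimal, because no smaller block in $B$ meets both crossings in (ii).

On the other hand, every gate has four alternating arms outside it, and these are independent of $\sR(B)$. Hence, for $\theta>0$,
\[
\P\big(B\text{ is a gate},\ \sR(B)<\theta\mathfrak q_k\big)\le C\,a_4(k,N)\,\P(\sR_k<\theta\mathfrak q_k).
\]
By Theorem~A(ii), we can fix $\theta$ so that the right-hand side is at most $\frac c2a_4(k,N)$ for all large $k$. Now take expectations in \eqref{eq:series} and use Theorem~A(ii) once more. For some $i_0$ and all $j>i_0$,
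\[
\mathfrak q_{k_j}\ge c\sum_{i_0\le i<j}(k_j/k_i)^2\,a_4(k_i,k_j)\,\mathfrak q_{k_i}.
\]
Independence gives $a_4(1,k_j)\le a_4(1,k_i)\,a_4(k_i,k_j)$. So the numbers $b_i=\mathfrak q_{k_i}/(k_i^2a_4(1,k_i))$ satisfy
\[
b_j\ge c\sum_{i_0\le i<j}b_i ,
\]
and therefore $b_j\ge c'(1+c)^j$. Since $b_j=k_j^{\zeta-3/4+o(1)}$ by (P1), we conclude that $\zeta>3/4$.
\end{proof}

\appendix
\section{Verification of the arm estimate \texorpdfstring{\eqref{eq:stab}}{}}\label{app}

Let $a^*(r,r')$ be the probability that some modification has four arms in $\sA(o;r,r')$. This event depends only on the labels in the annulus. So it suffices to show $a^*(1,\ell)\le C\ell^{-\theta}$ for $10\le\ell\le s$, where $\theta=5/4-\kappa$. By (P1), fix $b\ge100$ such that $a_4(2r,br/2)\le\frac12b^{-\theta}$ for all $r\ge b$.

Suppose that a modification has four arms in $\sA=\sA(o;r,br)$. Reset the sites of $X\cap\sA(o;2r,br/2)$, one at a time, to their states in $\omega_{1/2}$. If the four arms survive, then $\omega_{1/2}$ has four arms in $\sA(o;2r,br/2)$. Otherwise, resetting some site $v$ changes whether two boundary sites of $\sA$ are connected within $\sA$. Then some modification has four arms in $\sA(v;1,r/2)$. Hence
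\begin{equation}\label{eq:rec}
a^*(r,br)\le\tfrac12b^{-\theta}+Cb^2r^2\Delta_s\,a^*(1,r/2).
\end{equation}

We show by induction that $a^*(1,b^i)\le b^{-(i-1)\theta}$ whenever $i\ge1$ and $b^{i-1}\le s$. The case $i=1$ is trivial. Assume the bound for all indices up to $i$, and let $r=b^i\le s$. Then $a^*(1,r/2)\le b^{2\theta}r^{-\theta}$. So the last term in \eqref{eq:rec} is at most $Cr^{3/4+\kappa}\Delta_s\le Cn^{-3\kappa}$. For large $n$ this gives $a^*(r,br)\le b^{-\theta}$. By independence,
\[
a^*(1,b^{i+1})\le a^*(1,b^i)\,a^*(b^i,b^{i+1})\le b^{-i\theta},
\]
which completes the induction. Monotonicity in $\ell$ now gives \eqref{eq:stab}.

\end{document}
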